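\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\err}{\operatorname{err}}
\newcommand{\bx}{\mathbf x}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Slices of carpets and digits in independent bases]{Multiplicative shifts, slices of carpets, and digits in independent bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The multiplicative golden mean shift is the diagonal slice of a Bedford--McMullen carpet with bases $2$ and $4$. We study the corresponding problems for pairwise multiplicatively independent bases $b_1,\dots,b_k$. For every ergodic measure $\mu$ of $(\times b_1,\dots,\times b_k)$, the set of $x$ such that $(b_1^nx,\dots,b_k^nx)$ equidistributes for $\mu$ has Hausdorff dimension $\max\{0,\dim\mu-k+1\}$. For every carpet $K$ with independent bases and $\dim_HK\ge3/2$, all oblique slices have dimension at most $\dim_HK-1$. We also find the exact growth exponent of the number of integers almost all of whose digits, in each of the bases, lie in prescribed sets. This gives Furstenberg's intersection bound for any number of bases, and an approximate form of Graham's problem on $\binom{2m}{m}$ and $105$.
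\end{abstract}

\maketitle

\section{Introduction}

Let $x_n$ be the $n$-th binary digit of $x$. The multiplicative golden mean shift
$$
\Xi_G=\{x\in[0,1]:\ x_nx_{2n}=0\ \text{for all }n\}
$$
was introduced by Fan, Liao and Ma \cite{FLM}, whose aim was to find the dimension of level sets of multiple ergodic averages such as $\frac1N\sum_{n\le N}f(2^nx)g(4^nx)$.

\begin{theorem}[\cite{KPS,PS}]
The Hausdorff dimension of $\Xi_G$ is $0.81137\ldots$, which is less than its Minkowski dimension. Its Hausdorff measure in that dimension is infinite.
\end{theorem}

The carpets of Bedford and McMullen \cite{Mc} behave in the same way, and Peres and Solomyak \cite[Remark 1]{PS} noted that they knew of no direct connection. There is a simple one. If $y_n$ is the $n$-th digit of $x$ in base $4$, then $x_nx_{2n}=0$ exactly when $x_ny_n$ is even. So, up to a countable set, $\Xi_G$ is the diagonal slice of the carpet
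$$
K_G=\Bigl\{\Bigl(\sum x_n2^{-n},\sum y_n4^{-n}\Bigr):\ x_ny_n\ \text{is even for all }n\Bigr\}.
$$
The dimension of this slice exceeds $\dim_HK_G-1=\log_2(2+\sqrt2)-1=0.77155\ldots$. The reason is the resonance $4=2^2$, which splits the digits into independent chains. The computations in \cite{KPS,PS,FSW} rest on such a splitting. We treat the non-resonant case, for instance the averages of $f(2^nx)g(3^nx)$, where none is available.

Throughout, $k\ge2$, and $2\le b_1<\dots<b_k$ are integers with $\log b_i/\log b_l$ irrational for $i\ne l$. A \emph{line} is a map
$$
\ell(x)=(u_1x+v_1,\dots,u_kx+v_k),\qquad u_1\cdots u_k\neq0 .
$$
The main example is the diagonal. Let $\A=\prod_i\{0,\dots,b_i-1\}$, and let $S$ be the shift on $\Omega=\A^{\mathbb N}$. We view a point of $\Omega$ as an array with $k$ rows. Given a line, let $\omega(x)\in\Omega$ be the array whose $i$-th row is the base $b_i$ expansion of the fractional part of $u_ix+v_i$.

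For an $S$-invariant probability measure $\mu$, let $h_i(\mu)$ be the entropy of its projection to the first $i$ rows, with $h_0=0$. Put
$$
c_i(\mu)=1-\frac{h_i(\mu)-h_{i-1}(\mu)}{\log b_i}\in[0,1],\qquad c(\mu)=\sum_{i=1}^kc_i(\mu).
$$
The shift codes the map $T(y)=(b_1y_1,\dots,b_ky_k)$ of $\T^k$. By Kenyon and Peres \cite{KP}, an ergodic $\mu$ projects to a measure on $\T^k$ of dimension $k-c(\mu)$.

For a continuous $F:\Omega\to\R$, let $J_F$ be the interval of its integrals against invariant measures. For $t\in J_F$ put
$$
E_F(t)=\Bigl\{x:\ \frac1N\sum_{n<N}F(S^n\omega(x))\to t\Bigr\},\qquad I(t)=\inf\Bigl\{c(\mu):\int F\,d\mu=t\Bigr\}.
$$
Let $I_*$ be the largest convex function on $J_F$ below $\min\{I,1/k\}$. We write $t_+=\max\{t,0\}$. Our results are as follows.

\begin{theorem}\label{th-dim}
Fix any line.

{\bf (i)} For every ergodic $\mu$,
$$
\dim_H\{x:\ \omega(x)\ \text{is generic for }\mu\}=(1-c(\mu))_+ .
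$$
The inequality $\ge$ holds for every invariant $\mu$.

{\bf (ii)} For every continuous $F$ and $t\in J_F$,
$$
1-I(t)\le\dim_HE_F(t)\le1-I_*(t).
$$
If $F$ is H\"older, the bounds agree for all $t$ near the mean of $F$ under the uniform Bernoulli measure. They also agree at an endpoint $t$ of $J_F$ if $I(t)\le 1/k$.
\end{theorem}

For example, let $x_n$ and $y_n$ now be the binary and ternary digits of $x$. McMullen's formula gives $I(0)=2-\log_23<1/2$ for $F=x_1y_1$. Hence
$$
\dim_H\Bigl\{x:\ \frac1N\sum_{n\le N}x_ny_n\to0\Bigr\}=\log_2\frac32 .
$$

\begin{theorem}\label{th-slice}
Let $K\subset\T^k$ be compact, with $TK\subset K$. For every line,
$$
\dim_H\{x:\ell(x)\in K\}\le\max\{\dim_HK-k+1,\ 1-1/k\}.
$$
In particular, if $k=2$ and $\dim_HK\ge3/2$, then every such slice has dimension at most $\dim_HK-1$. If $K$ is a Bedford--McMullen carpet, with Assouad dimension $\dim_AK$, then $1-1/k=1/2$ can be replaced by $\frac12(\dim_AK-1)_+$.
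\end{theorem}

The lower bounds come from a counting theorem. Fix $R\ge1$ and integers $1\le n_i\le b_i$, and let
$$
s=\sum_{i=1}^k\frac{\log n_i}{\log b_i}-(k-1).
$$
Take a line with $1/R\le|u_i|\le R$, and sets $D_{i,p}\subset\{0,\dots,b_i-1\}$, $p\ge0$, with $\#D_{i,p}=n_i$. Let $\err_N(x)$ be the number of pairs $(i,p)$ with $0\le p<\lfloor\log_{b_i}N\rfloor$ for which
$$
\lfloor (u_ix+v_i)/b_i^p\rfloor \bmod b_i\ \notin\ D_{i,p}.
$$
If digits in different bases were independent, about $N^s$ integers below $N$ would have no errors.

\begin{theorem}\label{th-count}
Consider the intervals $[m,m+1)$, $m=0,\dots,N-1$.

{\bf (i)} For every $\eta>0$ there is $\eps>0$ such that, for large $N$, at most $N^{s_++\eta}$ of these intervals contain a point with $\err_N\le\eps\log N$.

{\bf (ii)} If $s>0$, then for every $\eps>0$ and large $N$, the inequality $\err_N\le\eps\log N$ holds throughout at least $N^{s-\eps}$ of these intervals.

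Both statements are uniform in the line and in the sets $D_{i,p}$.
\end{theorem}

\begin{corollary}\label{cor}
{\bf (i)} If $A_i\subset\T$ is closed and invariant under multiplication by $b_i$, then for every line the set $\{x\in[0,1]:\ell(x)\in\prod_iA_i\}$ has upper Minkowski dimension at most $(\sum_i\dim_HA_i-k+1)_+$.

{\bf (ii)} Let $s_0=\log_32+\log_53+\log_74-2=0.0259\ldots$. At most $N^{s_0+o(1)}$ integers $m<N$ have $\binom{2m}m$ coprime to $105$. For every $\eta>0$ and large $N$, there are at least $N^{s_0-\eta}$ integers $m<N$ such that every divisor of $\binom{2m}{m}$ of the form $3^a5^b7^c$ is at most $N^\eta$.
\end{corollary}

\noindent
{\bf Remarks.} 1. For $k=2$, Corollary~\ref{cor}(i) is Furstenberg's intersection conjecture \cite{Fu}, proved by Shmerkin \cite{Sh} and Wu \cite{Wu}; Austin \cite{Au} gave a third proof. Corso and Shmerkin \cite{CS} treated slices of $\prod_iA_i$ by hyperplanes. Upper bounds for integers with restricted digits in $k\ge3$ bases, including the first claim of Corollary~\ref{cor}(ii), were obtained by Burrell and Yu \cite{BY} under Schanuel's conjecture.

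2. Whether all oblique slices of a carpet with independent bases have dimension at most $(\dim_HK-1)_+$ is a question raised in \cite{Fr,AW}. Algom \cite{Al} proved the bound $(\dim_AK-1)_+$. Algom and Wu \cite{AW} multiplied it by $\dim_HK/\dim_AK$, which exceeds $\dim_HK-1$ whenever $\dim_HK<\dim_AK$. The carpet $K_G$ shows that Theorem~\ref{th-slice} fails for dependent bases.

3. Graham asked whether $\binom{2m}{m}$ is coprime to $105$ infinitely often. The exponent $s_0$ is the one predicted by Pomerance \cite{Po}. The closest predecessors of Theorem~\ref{th-count}(ii) that we know are due to Croot, Mousavi and Schmidt \cite{CMS} and to Bloom and Croot \cite{BC}. They found infinitely many integers with almost all digits small in several bases, provided the bases are sufficiently large. Our hypothesis is only $s>0$.

4. We do not settle Graham's problem, since Theorem~\ref{th-count}(ii) allows a small proportion of errors. Nor do we prove the sharp slicing bound for all carpets, or determine $\dim_HE_F(t)$ where $I_*(t)<I(t)$.

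\section{Preliminaries and the plan of the proofs}

We write $A\lesssim B$ for $A=O(B)$. The one deep result we use is the discretized restricted projection theorem, in the case of projections along a line.

\begin{theorem}[Gan, Guo and Wang {\cite[Theorem 2.1]{GGW}}]\label{th-ggw}
Let $\Gamma:[0,1]\to\R^{k+1}$ be smooth, with $\det(\Gamma',\dots,\Gamma^{(k+1)})\ne0$ everywhere. For each $\theta$ in a maximal $\delta$-separated subset of $[0,1]$, cover the unit ball, with bounded overlap, by $\delta$-tubes orthogonal to $\Gamma'(\theta),\dots,\Gamma^{(k)}(\theta)$.

Given $0<\beta<k$ and $\eta>0$, there is $\eps>0$ such that the following holds for small $\delta$. Let $\rho$ be a measure on the unit ball, of mass at least $\delta^\eps$, with $\rho(B(\bx,r))\le\delta^{-\eps}r^\beta$ for all $\bx$ and $r$. If a family of the tubes covers each point of the support of $\rho$ at least $\delta^{\eps-1}$ times, then it has at least $\delta^{-1-\beta+\eta}$ members.
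\end{theorem}

We also need an extension of Hoeffding's inequality.

\begin{lemma}[McDiarmid \cite{McD}]\label{lem-mcd}
Let $g$ be a function of $L$ independent variables which changes by at most $1$ when one variable is changed. For $t>0$, each of the events $g\ge\EE g+t$ and $g\le\EE g-t$ has probability at most $e^{-2t^2/L}$.
\end{lemma}

For a process $(X_p)$ write $X^n=(X_0,\dots,X_{n-1})$. Two standard facts about Shannon entropy will be used.
\begin{itemize}
\item[(E1)] If $X$ is finite-valued and $Y$ takes values in a compact metric space, then $H(X|Y)$ is a concave and weakly upper semicontinuous function of the law of $(X,Y)$.
\item[(E2)] If $(X_p)$ is a finite-valued stationary process, and $\mathcal Z$ is a zero entropy factor of the underlying system, then $H(X^n)-H(X^n|\mathcal Z)=o(n)$.
\end{itemize}
The second follows from the Abramov--Rokhlin formula.

We now arrange the digits by scale. Fix a prime $M>b_k$; \emph{Shannon entropies $H$ are taken to base $M$}. Put
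$$
\vartheta_i=\log M/\log b_i,\qquad m_i(p)=\lfloor p\vartheta_i\rfloor .
$$
Let $G$ be the closure of $\Z\vartheta$ in $\T^k$, with Haar measure $d\tau$. We identify $\T^k$ with $[0,1)^k$. Given a line and $x\in[0,1)$, define for $p\ge0$:
\begin{itemize}
\item $\tau_p=p\vartheta\in G$;
\item $j_p$, the $(p+1)$-st digit of $x$ in base $M$;
\item $d_p=(d_{p,i})_{i\le k}$, where $d_{p,i}$ is the word in row $i$ of $\omega(x)$ at the positions in $(m_i(p),m_i(p+1)]$.
\end{itemize}
Thus $a_p=(j_p,d_p)$ lists the digits which become visible between the scales $M^{-p}$ and $M^{-p-1}$. We have
\begin{equation}\label{eq-rel}
\tau_{p+1}=\tau_p+\vartheta,\qquad |d_{p,i}|=\lfloor\tau_{p,i}+\vartheta_i\rfloor .
\end{equation}
With $w(\tau)=(u_ib_i^{-\tau_i})_{i\le k}$, we also have
\begin{equation}\label{eq-w}
u_ib_i^{m_i(p)}=M^pw_i(\tau_p).
\end{equation}

All our results, including the lower bounds, are derived from the next proposition. In it, $e_p$ represents information which is essentially known before the scale $M^{-p}$ is reached.

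\begin{proposition}\label{prop-main}
For each $n$ in an infinite set, suppose we are given a line, a random point $x\in[0,1)$, and variables $e_p=e_p(x)$ with values in a fixed finite set. Let $\lambda_{n,p}$ be probability weights, either uniform on $0\le p<n$ or proportional to $1/p$ on $1\le p\le n$. Assume that
\begin{itemize}
\item[(a)] the slopes $u_i$ converge to nonzero limits as $n\to\infty$;
\item[(b)] for every $q$ and all $p\ge p_0(q)$, each value of $j^p$ leaves at most $k$ possibilities for $(e_p,\dots,e_{p+q-1})$;
\item[(c)] $\liminf_n\sum_p\lambda_{n,p}H(j_p|j^p)\ge\sigma$.
\end{itemize}
Let $\PP$ be a weak limit point of $\sum_p\lambda_{n,p}\operatorname{Law}\bigl((\tau_{p+q},a_{p+q},e_{p+q})_{q\ge0}\bigr)$. Then $\PP$ is stationary and satisfies \eqref{eq-rel}. If $\PP=\int\PP_\zeta\,d\zeta$ is its ergodic decomposition, then
\begin{equation}\label{eq-main}
\sigma\le\int(\alpha_\zeta-k)_+\,d\zeta,\qquad\text{where}\quad\alpha_\zeta=\lim_{q\to\infty}\frac1qH_\zeta(a^q|e^q)\le H_\zeta(a_0|e_0).
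\end{equation}
\end{proposition}

The limit process is a version of Furstenberg's CP-chain \cite{Fu}. The idea that the rotation, having zero entropy, is nearly independent of the digits comes from \cite{Wu,Au}. Theorem~\ref{th-ggw} lets us proceed without knowing that $G=\T^k$. It was applied to projections of self-similar measures in a similar spirit in \cite{AS}.

We prove the proposition in Section~\ref{sec-ent} and Theorem~\ref{th-count} in Section~\ref{sec-count}. Here is how an upper bound on entropy produces a lower bound on the count. At each scale, nearly all positions of the line allow many good continuations, and we choose among these greedily. If this procedure often led to an exceptional position, then $\alpha_\zeta$ would be too small for \eqref{eq-main} to hold. Sections~\ref{sec-low} and~\ref{sec-up} contain the dimension estimates.

\section{The entropy inequality}\label{sec-ent}

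Fix nonzero slopes $u_i$, and numbers $\alpha\ge0$ and $0<\eta<1$. Given $\delta>0$ and a finite multiset $Z\subset[0,1]^{k+1}$, call $\bx\in Z$ \emph{$\tau$-heavy} if more than $\delta^{-(\alpha-k)_+-\eta}$ points of $Z$ lie within distance $k\delta$ of $\bx+\R(1,w(\tau))$.

\begin{lemma}\label{lem-heavy}
There is $\eps>0$ such that, for small $\delta$, the condition
\begin{equation}\label{eq-frost}
\#(Z\cap B(\bx,r))\le\delta^{-\eps}(r/\delta)^\alpha\qquad\text{for all }\bx\text{ and }r\ge\delta
\end{equation}
implies $\int_G\#\{\bx\in Z:\bx\text{ is $\tau$-heavy}\}\,d\tau\le\delta^{3\eps-\alpha}$.
\end{lemma}

\begin{proof}
The tangent space $\mathfrak g\subset\R^k$ of $G$ is spanned by integer vectors. Since $\vartheta_i$ is irrational, one of these vectors has $g_i\neq0$, and then $g_i\log b_i\ne g_l\log b_l$ for all $l\ne i$. Hence, for a generic $g\in\mathfrak g$, the numbers $\chi_0=0$ and $\chi_i=g_i\log b_i$, $1\le i\le k$, are distinct. Fix such a $g$ with all $|g_i|<1$.

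Let $\gamma(\theta)=(e^{-\chi_i\theta})_{i=0}^k$, and define $\Gamma$ by
$$
\Gamma_i'(\theta)=e^{\chi_i\theta}\prod_{l\ne i}(\chi_i-\chi_l)^{-1},\qquad 0\le i\le k.
$$
By Vandermonde's formula, $\Gamma$ satisfies the hypothesis of Theorem~\ref{th-ggw}. By Lagrange interpolation, $\gamma$ is orthogonal to $\Gamma',\dots,\Gamma^{(k)}$. For each $\tau\in G$, the interval $[0,1]$ splits into at most $k+1$ pieces, on each of which $(1,w(\tau+\theta g))=Y\gamma(\theta)$ for some diagonal matrix $Y$. These matrices and their inverses are uniformly bounded.

Put $\beta=\min\{\alpha,k\}-\eta/2$. Note that $\#Z\lesssim\delta^{-\eps-\alpha}$. If $\beta\le0$ and $\eps<\eta/2$, there are no heavy points, so assume $\beta>0$.

Suppose the conclusion fails. Replace $\tau$ by $\tau+\theta g$ in the integral and average over $\theta$. We obtain one matrix $Y$ such that the number of points heavy in the direction $Y\gamma(\theta)$ has integral $\gtrsim\delta^{3\eps-\alpha}$ over $[0,1]$. After applying $Y^{-1}$ and a fixed contraction, we may assume that $Y$ is the identity and $Z\subset B(0,1/2)$; only constants change. There is then a subset $Z'\subset Z$ with $\#Z'\gtrsim\delta^{3\eps-\alpha}$, each point of which is heavy for a set of $\theta$ of measure $\gtrsim\delta^{4\eps}$.

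Spread mass $\delta^\alpha$ uniformly over the $\delta$-ball about each point of $Z'$. The resulting measure $\rho$ has mass $\gtrsim\delta^{3\eps}$, and $\rho(B(\bx,r))\lesssim\delta^{-\eps}r^\beta$. Select a tube with parameter $\theta$ if it meets the ball about a point which is heavy for some parameter within $\delta$ of $\theta$. The selected tubes cover each point of the support $\gtrsim\delta^{4\eps-1}$ times. A bounded dilate of each of them contains more than $\delta^{-(\alpha-k)_+-\eta}$ points of $Z$, so their number is
$$
\lesssim\delta^{-1}\delta^{-\eps-\alpha}\delta^{(\alpha-k)_++\eta}=\delta^{-1-\beta+\eta/2-\eps}.
$$
For small $\eps$ this contradicts Theorem~\ref{th-ggw}, applied with $\eta/4$.
\end{proof}

For a sequence satisfying \eqref{eq-rel}, let $\xi\in[0,1]$ have base $M$ digits $j_0j_1\dots$, and let $y_i\in[0,1]$ have base $b_i$ digits $d_{0,i}d_{1,i}\dots$. Define the \emph{offset}
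$$
z=y-\xi\,w(\tau_0)\in\R^k .
$$

\begin{lemma}\label{lem-stat}
For every stationary process $(\tau_p,a_p,e_p)$ satisfying \eqref{eq-rel}, with $e_p$ finite-valued,
$$
\limsup_{n\to\infty}\frac1nH(j^n|z,e^n,\tau_0)\le\int(\alpha_\zeta-k)_+\,d\zeta .
$$
\end{lemma}

\begin{proof}
Let $\bx(a^n)=(\xi',y')$ be the truncation of $(\xi,y)$ to the digits listed in $a^n$, and put $\hat z_n=\lfloor M^n(y'-\xi'w(\tau_0))\rfloor\in\Z^k$. Given $z$, this vector takes boundedly many values. It therefore suffices to prove the bound for $H(a^n|\hat z_n,e^n,\tau_0)$.

The pair $(\tau_0,\zeta)$ generates a zero entropy factor, and $\hat z_n$ is a function of $(a^n,\tau_0)$. By (E2),
\begin{align*}
H(a^n|\hat z_n,e^n,\tau_0)&\le H(a^n,e^n)-H(\hat z_n,e^n|\tau_0,\zeta)\\
&=H(a^n|\hat z_n,e^n,\tau_0,\zeta)+o(n).
\end{align*}
By Fatou's lemma we may thus assume that the process is ergodic, with $\alpha_\zeta=\alpha$. The law of $\tau_0$ is Haar measure, by unique ergodicity.

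Fix $\eta$, take $\eps$ from Lemma~\ref{lem-heavy}, and let $\delta=M^{-n}$. Call a value of $(a^n,e^n)$ \emph{regular} if
$$
\bigl|\log_M\PP(a_p,\dots,a_{n-1}\,|\,e_p,\dots,e_{n-1})+\alpha(n-p)\bigr|\le\eps n/2\qquad(0\le p<n).
$$
This has probability $1-o(1)$, by the Shannon--McMillan--Breiman theorem for the time reversals of $(a_p,e_p)$ and $(e_p)$. For each value of $e^n$, let $Z(e^n)$ be the multiset of points $\bx(a^n)$ with $(a^n,e^n)$ regular.

We check \eqref{eq-frost}. Given $e^n$, a prefix $a^p$ has at most $M^{\alpha(n-p)+\eps n/2}$ regular extensions. By \eqref{eq-rel}, there are at most $(p+1)^k$ patterns of word lengths in $a^p$. For each pattern, the prefixes correspond to the boxes of a grid with sides comparable to $M^{-p}$. So a ball of radius $M^{-p}$ contains $\lesssim n^kM^{\alpha(n-p)+\eps n/2}$ points of $Z(e^n)$. This gives \eqref{eq-frost} for large $n$.

Let $\Lambda=\PP(a^n,e^n|\tau_0)/\PP(a^n,e^n)$. By (E2), $\EE\log\Lambda=o(n)$. The negative part of $\log\Lambda$ has bounded mean, since $\EE\Lambda^{-1}\le1$. Hence $\Lambda\le\delta^{-\eps}$ with probability $1-o(1)$. By Lemma~\ref{lem-heavy}, the probability that $(a^n,e^n)$ is regular, $\Lambda\le\delta^{-\eps}$, and $\bx(a^n)$ is $\tau_0$-heavy in $Z(e^n)$ is at most
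$$
\delta^{-\eps}\cdot\delta^{\alpha-\eps/2}\cdot\delta^{3\eps-\alpha}=o(1).
$$
Thus, with probability $1-o(1)$, the pair is regular and $\bx(a^n)$ is not heavy. Given $(\hat z_n,e^n,\tau_0)$, at most $\delta^{-(\alpha-k)_+-\eta}$ words $a^n$ have these properties, because their points lie within $k\delta$ of the line through any one of them. It follows that
$$
H(a^n|\hat z_n,e^n,\tau_0)\le n\bigl((\alpha-k)_++\eta\bigr)+o(n),
$$
and $\eta$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-main}]
The weights are asymptotically shift invariant, so $\PP$ is stationary. The events $\tau_{p,i}=0$ are $\PP$-null. Hence \eqref{eq-rel} passes to the limit. By (a), the offsets converge in law, jointly with the process, to the offset defined by the limiting slopes.

Before the passage to the limit, let $z_p$ be the offset of the sequence shifted $p$ times, and let $x^{(p)}=M^{-p}\lfloor M^px\rfloor$. By \eqref{eq-w},
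$$
z_{p,i}\equiv b_i^{m_i(p)}(u_ix^{(p)}+v_i)\pmod 1 .
$$
As $z_p$ is bounded, it takes boundedly many values given $j^p$. Together with (b), this gives, for $p\ge p_0(q)$,
$$
H(j_p,\dots,j_{p+q-1}|z_p,e_p,\dots,e_{p+q-1})\ge\sum_{l=p}^{p+q-1}H(j_l|j^l)-C,
$$
where $C$ does not depend on $n,p,q$. Average over $p$, and use (c) and (E1). We get $H(j^q|z,e^q,\tau_0)\ge\sigma q-C$ under $\PP$. Now apply Lemma~\ref{lem-stat}.
\end{proof}

\section{Counting integers with restricted digits}\label{sec-count}

In both parts of Theorem~\ref{th-count} we take $n=\log_MN+O(1)$ and apply Proposition~\ref{prop-main}, with uniform weights, to the rescaled line
\begin{equation}\label{eq-line}
\tilde\ell_i(x)=(u_iM^nx+v_i)\,b_i^{-m_i(n)},\qquad x\in[0,1).
\end{equation}
Its slopes have modulus between $1/R$ and $Rb_k$, so (a) holds along a subsequence. The word $d_{0,i}\dots d_{n-1,i}$ consists of the digits of $u_iM^nx+v_i$ in the places $m_i(n)-1,\dots,0$. Each of these digits has a prescribed set $D_{i,p}$, and we call it \emph{wrong} if it lies outside that set. The variables $e_p$ will be nonrandom, so (b) is trivial. Their values for $p\ge n$ do not affect the limit.

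\begin{proof}[Proof of Theorem~\ref{th-count}(i)]
Suppose the claim fails. Then there are $\sigma>s_+$ and a sequence of lines, digit sets and $N\to\infty$, for which at least $N^\sigma$ of the intervals contain a point with $\err_N=o(\log N)$. Fix $M$ and let $n=\lceil\log_MN\rceil$. Choose one such point in each of these intervals, and let $M^nx$ be uniformly distributed among the chosen points. Then $H(j^n)\ge\sigma(n-1)$, which gives (c).

Let $e_p$ list the sets prescribed for the digits of $d_p$. Under $\PP$, almost surely no digit is wrong. The word $d_{0,i}$ has mean length $\vartheta_i$ in each ergodic component, so
$$
\alpha_\zeta\le H_\zeta(a_0|e_0)\le1+\sum_i\vartheta_i\log_Mn_i=k+s .
$$
Now \eqref{eq-main} gives $\sigma\le s_+$, a contradiction.
\end{proof}

For the lower bound we first show that, within a single step, nearly all positions of the line are favourable. Let $L_i\in\{\lfloor\vartheta_i\rfloor,\lfloor\vartheta_i\rfloor+1\}$ and $V=\prod_i\Z/b_i^{L_i}\Z$. Prescribe a set of $n_i$ digits for each of the $L_i$ places in the $i$-th factor. Let $w\in\R^k$ satisfy $(Rb_k)^{-1}\le|w_i|\le Rb_k$, and put $C_1=Rb_k+2$.

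Given $\eps>0$, call $j\in\{0,\dots,M-1\}$ \emph{good for} $Q\in V$ if each of the elements
\begin{equation}\label{eq-Q}
Q+\lfloor jw\rfloor+\Delta,\qquad \Delta\in\Z^k,\ \|\Delta\|_\infty\le C_1,
\end{equation}
has at most $\eps\log M$ wrong digits. Call $Q$ \emph{exceptional} if fewer than $M^{s-\eps}$ values of $j$ are good for it.

\begin{lemma}\label{lem-step}
Let $s>0$ and $0<\eps<s/2$. There is $c\in(0,s/2)$ such that, for all large $M$, the proportion of exceptional $Q$ is at most $M^{-c}$. This is uniform in the $L_i$, in $w$, and in the digit sets.
\end{lemma}

\begin{proof}
Since $s>0$, every $n_i$ is at least $2$. Call a place of $y\in V$ \emph{unstable} if the $r$ digits immediately below it are equal. If $y$ is uniform among the elements with no wrong digit, a given place is unstable with probability at most $2^{1-r}$. Fix $r$, independently of $M$, so that at least half of these elements have at most $(\eps/2)\log M$ unstable places. Let $D$ be the set of those which do. Then $\#D/\#V\gtrsim M^{s-1}$.

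The function $f(Q)=\#\{0\le j<M:Q+\lfloor jw\rfloor\in D\}$ has mean $\gtrsim M^s$. By Theorem~\ref{th-count}(i), $f\le M^{s+o(1)}$ everywhere. Therefore $B=\{f\ge M^{s-\eps}\}$ has proportion at least $M^{-o(1)}$.

Let $g(Q)$ be the least number of digits of $Q$ that must be changed to reach $B$. The total number of digits is comparable to $\log M$. The lower tail in Lemma~\ref{lem-mcd} gives $\EE g=o(\log M)$. The upper tail then gives
$$
g(Q)\le\frac{\eps\log M}{4(r+2)}
$$
outside a set of proportion at most $M^{-c}$, for some $c\in(0,s/2)$.

Take such a $Q$, a nearest $Q'\in B$, and $j$ with $y=Q'+\lfloor jw\rfloor\in D$. It remains to show that $j$ is good for $Q$. Consider a place $p$ in the $i$-th factor such that $b_i^{p-r-1}\ge C_1$, and $Q,Q'$ agree in the places $p-r-1,\dots,p$. Modulo $b_i^{p+1}$, the number $(Q-Q'+\Delta)_i$ equals an integer of modulus less than $b_i^{p-r}$. Adding it to $y_i$ can change the digit in place $p$ only if the $r$ digits below it are all $0$ or all $b_i-1$. So the number of wrong digits in \eqref{eq-Q} is at most
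$$
(\eps/2)\log M+(r+2)g(Q)+O(1)\le\eps\log M. \qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-count}(ii)]
Let $\eps<s/2$. Take $c$ from Lemma~\ref{lem-step}, fix a large prime $M$, and let $n=\lfloor\log_MN\rfloor$. Define $\sigma$ by $M^\sigma=\lceil M^{s-\eps}\rceil$, so that $\sigma>c$.

At step $p<n$ we use Lemma~\ref{lem-step} with $L_i=m_i(p+1)-m_i(p)$, with the sets prescribed for $d_p$, and with the vector $w=w(\tau_{p+1})$ of the line \eqref{eq-line}. Define $Q_p\in V$ by
$$
Q_{p,i}=\bigl\lfloor b_i^{m_i(p+1)}\tilde\ell_i(x^{(p)})\bigr\rfloor\bmod b_i^{L_i},\qquad x^{(p)}=M^{-p}\lfloor M^px\rfloor.
$$
It depends only on $j^p$. Viewing $d_p$ as an element of $V$, we get from \eqref{eq-w} that
\begin{equation}\label{eq-d}
d_p=Q_p+\lfloor j_pw\rfloor+\Delta,\qquad\|\Delta\|_\infty\le C_1 .
\end{equation}

For each $p$ and $Q$ choose a set $J_p(Q)$ of exactly $M^\sigma$ digits in base $M$. We require all of them to be good for $Q$, unless $Q$ is exceptional. Exactly $M^{\sigma n}$ sequences $j^n$ satisfy $j_p\in J_p(Q_p)$ for all $p<n$. Choose one uniformly at random, and let $x$ be the number with these digits. Then $H(j_p|j^p)=\sigma$ for $p<n$.

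We claim that exceptional steps are rare. Let $U_p$ be the set of all pairs $(j,Q+\lfloor jw\rfloor+\Delta)$ with $Q\in V$, $j\in J_p(Q)$ and $\|\Delta\|_\infty\le C_1$. Let $U_p'\subset U_p$ be the set obtained in the same way from the exceptional $Q$ alone. By \eqref{eq-d}, we always have $a_p\in U_p$, and $a_p\in U_p'$ if $Q_p$ is exceptional. Moreover,
$$
\#U_p\le C_2M^{k+\sigma},\qquad\#U_p'\le C_2M^{k+\sigma-c},
$$
where $C_2$ does not depend on $M$.

Take any sequence of lines, digit sets and $N\to\infty$, and apply Proposition~\ref{prop-main} along a subsequence, with $e_p=(U_p,U_p')$. Revealing first whether $a_0\in U_0'$, we see that
$$
\alpha_\zeta-k\le H_\zeta(a_0|e_0)-k\le\log_M(2C_2)+\sigma-c\,\PP_\zeta(a_0\in U_0').
$$
The right side is positive. So \eqref{eq-main} gives
$$
\PP(a_0\in U_0')\le\kappa:=\frac{\log(2C_2)}{c\log M}.
$$
The sequence was arbitrary. Hence, for large $N$ and uniformly in the data, the expected number of exceptional steps is at most $2\kappa n$.

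At least half of our sequences $j^n$ therefore have at most $4\kappa n$ exceptional steps. For every $x$ beginning with one of them, \eqref{eq-d} gives
$$
\err_N(M^nx)\le\eps n\log M+O\bigl((\kappa n+1)\log M\bigr).
$$
This is at most $2\eps\log N$ if $M$, and then $N$, are large enough. We have found at least $\frac12M^{\sigma n}\ge N^{s-2\eps}$ intervals, which proves the claim with $2\eps$ in place of $\eps$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
(i) Use the bases $b_i^r$, and prescribe as digits the words of length $r$ which occur in expansions of points of $A_i$. There are $b_i^{r(\dim_HA_i+o(1))}$ of these as $r\to\infty$, since the Hausdorff and Minkowski dimensions of $A_i$ agree. Apply Theorem~\ref{th-count}(i) to the line $x\mapsto(b_i^{rl_i}(u_ix/N+v_i))_i$, where $l_i=\lfloor\log N/(r\log b_i)\rfloor$. Let $N\to\infty$, and then $r\to\infty$.

(ii) By Kummer's theorem, the exponent of a prime $p$ in $\binom{2m}{m}$ is the number of carries in the addition $m+m$ in base $p$. It vanishes exactly when all digits of $m$ are less than $p/2$. So the first claim follows from Theorem~\ref{th-count}(i).

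For the second, use the bases $p^r$, $p=3,5,7$. Prescribe the blocks of $r$ digits less than $p/2$ whose leading digit is $0$. The corresponding $s$ tends to $s_0$ as $r\to\infty$. A prescribed block never passes on a carry, and contains none unless it receives one. So the total number of carries is at most $2r(\err_N(m)+3)$. Apply Theorem~\ref{th-count}(ii) with $r$ large and then $\eps$ small.
\end{proof}

\section{Lower estimates of Hausdorff dimension}\label{sec-low}

Fix a line and an invariant measure $\mu$ with $\sigma=1-c(\mu)>0$. We construct a set of dimension at least $\sigma$ on which $\omega(x)$ is generic for $\mu$. This gives both lower bounds in Theorem~\ref{th-dim}. Let $\pi_i$ denote restriction to the first $i$ rows.

\medskip\noindent\underline{Step 1: typical blocks.}
There are integers $r_q\to\infty$, with $r_q$ dividing $r_{q+1}$, and sets $\mathcal D_q\subset\A^{r_q}$ with the following properties.
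\begin{itemize}
\item As $q\to\infty$, the frequency of each fixed word in the elements of $\mathcal D_q$ tends uniformly to its $\mu$-measure.
\item Every element of $\pi_{i-1}\mathcal D_q$ has the same number $b_i^{r_q\gamma_{q,i}}$ of extensions in $\pi_i\mathcal D_q$, and $\gamma_{q,i}\to1-c_i(\mu)$.
\end{itemize}
Indeed, take a large $l$ and a rational probability vector on $\A^l$ close to the marginal of $\mu$. Let $\mathcal D_q$ consist of all concatenations of a suitable large number of words from $\A^l$ with exactly these frequencies. Permutations of the words act transitively on each $\pi_i\mathcal D_q$, so the number of extensions is constant. Stirling's formula gives its growth rate. We may assume that all the numbers
$$
s_q=\sum_i\min\{\gamma_{q-1,i},\gamma_{q,i}\}-(k-1),\qquad q\ge2,
$$
are positive, since $s_q\to\sigma$.

Let $0=P_1<P_2<\cdots$ increase rapidly, with $r_q$ dividing $P_q$. Divide the positions in $(P_q,P_{q+1}]$ into blocks of length $r_q$. Given $\omega\in\Omega$, define its \emph{correction} $\omega^*$ on each block, one row at a time. Keep row $i$ if it extends the corrected rows $1,\dots,i-1$ to an element of $\pi_i\mathcal D_q$. Otherwise replace it by the lexicographically first row that does. If $r_q/P_q\to0$, then every $\omega^*$ is generic for $\mu$. It is thus enough to make $\omega(x)$ and $\omega(x)^*$ differ on a set of positions of density zero.

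\medskip\noindent\underline{Step 2: nested intervals.}
Let $\delta_n=k^{-n}/n!$ and $t_i(n)=\log(1/\delta_n)/\log b_i$. Start with one interval of length $\delta_{n_0}$, where $n_0$ is large. Suppose an interval $W$ of length $\delta_n$ has been constructed, and let $q=q(n)$ be the largest index with $P_q\le t_1(n+1)$. If the $P_q$ increase fast enough, then
$$
(t_i(n)-r_q,\ t_i(n+1)]\subset(P_{q-1},P_{q+1}]\qquad\text{for all }i.
$$

For $l<k$ and large $n$ we have $b_l^{-t_{l+1}(n+1)}>|u_l|\delta_n$, because $b_l<b_{l+1}$. So the part of row $l$ of $\omega(x)$ up to position $t_{l+1}(n+1)$ changes at most once as $x$ crosses $W$. Choose a subinterval $W'$ of length $\delta_n/k=(n+1)\delta_{n+1}$ in whose interior none of these $k-1$ changes occurs.

Write the points of $W'$ as $x=x_0+\delta_{n+1}X$, where $0\le X<N=n+1$. Consider the line
$$
X\mapsto\bigl(b_i^{p_i}(u_ix+v_i)\bigr)_{i\le k},\qquad p_i=r_q\lfloor t_i(n+1)/r_q\rfloor,
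$$
with the bases $b_i^{r_q}$. The moduli of its slopes are bounded above and below in terms of $q$ and the $u_i$. The digits examined by $\err_N$ are stretches of $r_q$ positions in the rows of $\omega(x)$. In row $i$ they cover $(t_i(n),t_i(n+1)]$, apart from $O(r_q)$ positions.

Each stretch is either one block of length $r_q$ or a union of blocks of length $r_{q-1}$. On a stretch of row $i$, the rows $1,\dots,i-1$ are the same for all interior points of $W'$. So there is a fixed set of at least $b_i^{r_q\min\{\gamma_{q-1,i},\gamma_{q,i}\}}$ words which the correction leaves unchanged there. Prescribe a subset of exactly this size.

Apply Theorem~\ref{th-count}(ii) with $\eps=1/(qr_q)$. We choose $P_q$ so large that every $n$ with $q(n)=q$ is large enough for this, and also satisfies $r_q\le(\log n)/q$. We obtain at least $(n+1)^{s_q-\eps}$ disjoint subintervals of $W$ of length $\delta_{n+1}$, which we take as the children of $W$. For $x$ in a child, the correction changes $O((\log n)/q)$ entries of row $i$ in $(t_i(n),t_i(n+1)]$. Here we ignore the countably many endpoints.

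\medskip\noindent\underline{Step 3: conclusion.}
The length of $(t_i(n),t_i(n+1)]$ is comparable to $\log n$, and $q(n)\to\infty$. Hence $\omega(x)$ is generic for $\mu$ on the limit set. Divide mass equally among the children of each interval. An interval of generation $n$ then has mass at most $\delta_n^{\sigma-o(1)}$, and $\log\delta_{n+1}/\log\delta_n\to1$. By the mass distribution principle, the limit set has dimension at least $\sigma$. \qed

\section{Upper bounds for Hausdorff dimension}\label{sec-up}

At a given scale, the $k$ rows are read at very different positions, and the digit frequencies there need not agree. In \cite{Mc,PS} this is handled by a telescoping sum over a geometric sequence of scales. Logarithmic averaging plays the same role here.

\begin{proposition}\label{prop-up}
Fix a line, and let $E\subset\R$ be a Borel set with $\dim_HE>\sigma>0$. There are a probability measure $\nu$ on $E$ and an invariant measure $\bar\mu$, which is a limit point of
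\begin{equation}\label{eq-log}
\frac1{\log n}\sum_{q=1}^n\frac1q\int\delta_{S^q\omega(x)}\,d\nu(x),
\end{equation}
with the following property. There are random ergodic measures $\mu_1,\dots,\mu_k$ on a common probability space, each distributed according to the ergodic decomposition of $\bar\mu$, such that
\begin{equation}\label{eq-up}
\sigma\le\EE\Bigl(1-\sum_ic_i(\mu_i)\Bigr)_+ .
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $E\subset[0,1)$. By Frostman's lemma, $E$ carries a probability measure with $\nu(W)\lesssim|W|^\sigma$ for all intervals $W$. Fix $M$, and let $x$ have law $\nu$. Then $H(j^p)\ge\sigma p-O(1)$. Summation by parts gives condition (c) of Proposition~\ref{prop-main} for the logarithmic weights.

Let $B_{p,i}$ be the part of $\omega(x)$, with all its rows, at the positions in $(m_i(p),m_i(p+1)]$. Its $i$-th row is $d_{p,i}$. Let $e_p=(\pi_{i-1}B_{p,i})_{i\le k}$. For $l<k$, fixed $q$ and large $p$, we have $b_l^{-m_{l+1}(p+q)}>|u_l|M^{-p}$. This gives (b), as in Step 2 of Section~\ref{sec-low}.

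Pass to a subsequence along which the averaged laws converge with the $B_{p,i}$ adjoined, and \eqref{eq-log} converges to a measure $\bar\mu$. Decompose the enlarged process into ergodic components $\PP_\zeta$. They project to the ergodic decomposition of the original process, so \eqref{eq-main} holds. For each component put
$$
\mu_i=\frac1{\vartheta_i}\,\EE_\zeta\sum_{0\le q<|B_{0,i}|}\delta_{S^q(B_{0,i}B_{1,i}\dots)} .
$$
This is a factor of a tower over $\PP_\zeta$, so it is ergodic. The tower has mean height $\vartheta_i$, and the sequence of heights has zero entropy. By Abramov's formula, the process $(\pi_lB_{p,i})_p$ has entropy $\vartheta_ih_l(\mu_i)/\log M=h_l(\mu_i)/\log b_i$ to base $M$. Subadditivity of conditional entropy now gives
$$
\alpha_\zeta\le1+\sum_i\frac{h_i(\mu_i)-h_{i-1}(\mu_i)}{\log b_i}=k+1-\sum_ic_i(\mu_i),
$$
and \eqref{eq-up} follows. Finally,
$$
\int\mu_i\,d\zeta=\lim_n\frac1{\log n}\sum_{p=1}^n\frac1{p\vartheta_i}\sum_{m_i(p)\le q<m_i(p+1)}\int\delta_{S^q\omega(x)}\,d\nu(x).
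$$
Here $1/(p\vartheta_i)=1/q+O(q^{-2})$, and the terms with $q>n$ have total weight $O(1/\log n)$. So the limit is $\bar\mu$, for every $i$. Uniqueness of the ergodic decomposition completes the proof.
\end{proof}

\begin{lemma}\label{lem-trunc}
In Proposition~\ref{prop-up}, suppose that $c_i(\mu_1)\ge\kappa_i$ almost surely for each $i$, and put $\Theta=1-\sum_i\kappa_i$. Then $\Theta>0$ and
$$
\sigma\le\EE\max\{1-c(\mu_1),\ (1-1/k)\Theta\}.
$$
\end{lemma}

\begin{proof}
By \eqref{eq-up}, $\Theta\ge\sigma>0$. Let $c_i'=c_i-\kappa_i$ and $c'=\sum_ic_i'$. Put $\tilde c_i=c_i'\min\{1,\Theta/(kc')\}$, with $\tilde c_i=0$ if $c'=0$. Then $\tilde c_i\le\min\{c_i',\Theta/k\}$, so
$$
\Bigl(1-\sum_ic_i(\mu_i)\Bigr)_+=\Bigl(\Theta-\sum_ic_i'(\mu_i)\Bigr)_+\le\Theta-\sum_i\tilde c_i(\mu_i).
$$
Since the $\mu_i$ have the same law, the right side has mean $\Theta-\EE\min\{c'(\mu_1),\Theta/k\}$. This is the asserted bound.
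\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-dim}]
Only the upper bounds remain. In (i) we have $\bar\mu=\mu$, so every $\mu_i$ equals $\mu$, and \eqref{eq-up} gives $\sigma\le(1-c(\mu))_+$. (The same holds if we only require equidistribution in $\T^k$. The $\mu_i$ then have the same image as $\mu$, hence the same entropies, since the coding is finite-to-one.)

In (ii) we have $\int F\,d\bar\mu=t$. Lemma~\ref{lem-trunc} with $\kappa_i=0$ and Jensen's inequality give
$$
1-\sigma\ge\EE\min\{c(\mu_1),1/k\}\ge\EE\,I_*\Bigl(\int F\,d\mu_1\Bigr)\ge I_*(t).
$$
At an endpoint of $J_F$ we have $I_*=\min\{I,1/k\}$.

Now let $F$ be H\"older, with mean $\bar t$, and suppose $J_F$ is not a single point. The function $I$ is convex, because $c$ is affine. Also $c(\mu)\log b_1\le\log\#\A-h_k(\mu)$. The equilibrium states of $\theta F$, for small $\theta$, show that $\bar t$ is interior to $J_F$ and that $0\le I(t)\lesssim(t-\bar t)^2$ near $\bar t$. So for $t$ close to $\bar t$, a supporting line of $I$ at $t$ stays below $1/k$ on $J_F$. For such $t$ we have $I_*(t)=I(t)$.
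\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-slice}]
Apply Proposition~\ref{prop-up} to the slice. The ergodic components of $\bar\mu$ project to measures on $K$. By the Kenyon--Peres formula, $1-c(\mu_1)\le\dim_HK-k+1$ almost surely. Lemma~\ref{lem-trunc} with $\kappa_i=0$ gives the first bound.

Let $K$ be a carpet with digit set $D\subset\A$. Suppose that $n_1$ digits in base $b_1$ occur in $D$, and that the largest number of elements of $D$ sharing one such digit is $n_2$. Then $\dim_AK=\log_{b_1}n_1+\log_{b_2}n_2$, by Mackay \cite{Ma}. For all but countably many $x$ in the slice we have $\omega(x)\in D^{\mathbb N}$, so $\bar\mu$ is supported on $D^{\mathbb N}$. We may therefore take $\kappa_i=1-\log_{b_i}n_i$ in Lemma~\ref{lem-trunc}. This gives $\Theta=\dim_AK-1$ and the second bound.
\end{proof}

\end{document}
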